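\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\pd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Div}{Div}

\begin{document}

\title{Blow-up in weak $L^3$ for the unforced 3D Navier--Stokes equations in a bounded domain}
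\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a bounded domain in $\R^3$, smooth except at one boundary point, and a smooth compactly supported initial velocity, for which the solution of the incompressible Navier--Stokes equations with no force and no-slip boundary condition blows up in finite time. The solution stays bounded in $L^{3,\infty}$ up to the singular time. On the other hand, smallness in $L^\infty(0,T;L^{3,\infty})$ prevents blow-up in every domain. Hence the smallness assumption in this endpoint criterion cannot be dropped in general domains, even for strong solutions.
\end{abstract}

\section{Introduction}

We consider the Navier--Stokes equations in a bounded domain $\Om\subset\R^3$,
\begin{equation}\label{NS}
\pd_tu-\Delta u+(u\cdot\nb)u+\nb p=0,\quad \dv u=0,\quad u|_{\pd\Om}=0,\quad u|_{t=0}=u_0 .
\end{equation}
Let $\cD(\Om)$ be the space of smooth divergence-free fields with compact support in $\Om$, and let $V(\Om)$ be its closure in $H^1$. We ask whether a bound of arbitrary size in $L^\infty(0,T;L^{3,\infty}(\Om))$ excludes a singularity at time $T$.

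\begin{definition}
A \emph{strong solution} on $[0,T)$ is a field $u\in C([0,T);V(\Om))$ which satisfies \eqref{NS} when tested with elements of $V(\Om)$. It \emph{blows up} at $T<\infty$ if $\|\nb u(t)\|_{L^2}\to\infty$ as $t\uparrow T$.
\end{definition}

No regularity of $\pd\Om$ is needed here. Every $u_0\in V(\Om)$ generates a unique strong solution, which is either global or blows up; see Section \ref{S2.1} and Monniaux \cite{Mon}. While it exists, it agrees with every Leray--Hopf solution with the same data \cite{Sohr}.

The class $L^\infty_tL^{3,\infty}_x$ lies at the end of Serrin's scale \cite{Ser}. Escauriaza, Seregin and \v Sver\'ak \cite{ESS} showed that a bound in $L^\infty_tL^3_x$ excludes interior singularities. For weak $L^3$, Kim and Kozono \cite{KK} proved interior regularity of weak solutions whose norm is small, and Luo and Tsai \cite{LT} proved it for distributional solutions, with a mild condition on the pressure. The removal of smallness is a form of the problem of Type I singularities. Such singularities have been excluded for axisymmetric flows \cite{CSTY,KNSS} and for some rotated self-similar flows \cite{PV}.

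In the opposite direction, OpenAI \cite{OAI} constructed blow-up in the presence of a smooth force; see also Lei and Ren \cite{LR}. That singularity is of Type II, and Constantin, Ignatova and Vicol \cite{CIV} showed that the force in such a construction cannot vanish near the singular point. Cheskidov, Dai and Palasek \cite{CDP} obtained unforced solutions which are singular as $t$ decreases to a given time, through non-uniqueness. Tao \cite{Tao} proved blow-up for an averaged equation. For the Euler equations, Elgindi and Jeong \cite{EJ} produced blow-up at a singular point of the boundary. To our knowledge, no blow-up of a strong solution of \eqref{NS} was known in any bounded domain. Our main result provides one.

\begin{theorem}\label{thm1}
There are a bounded domain $\Om\subset\R^3$, with $0\in\pd\Om$ and $\pd\Om\setminus\{0\}$ of class $C^\infty$, and $u_0\in\cD(\Om)$, such that the strong solution of \eqref{NS} blows up at a finite time $T$ and satisfies
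\begin{equation}\label{typeI}
\sup_{0<t<T}\Big(\|u(t)\|_{L^{3,\infty}(\Om)}+(T-t)^{1/8}\|u(t)\|_{L^4(\Om)}\Big)<\infty .
\end{equation}
\end{theorem}

\emph{Comments on Theorem \ref{thm1}}:
\begin{enumerate}
\item The equations are not modified. There is no force, and the walls are at rest.
\item Both quantities in \eqref{typeI} are scale invariant, so the blow-up is of Type I.
\item The blow-up is a nonlinear effect. In the same domain $\|\nb u\|_{L^2}$ is nonincreasing along the Stokes flow, and Theorem \ref{thm2} below applies.
\item The singularity forms at the origin. Near this point $\Om$ is invariant under a dilation, and it is not Lipschitz, since small obstacles accumulate there. We do not decide whether singularities can form in the interior or in a smooth domain. The theorem shows that they cannot be excluded, even under \eqref{typeI}, by an argument valid in all domains.
\end{enumerate}

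The small-norm criterion, in contrast, does not see the boundary.

\begin{theorem}\label{thm2}
There is an absolute constant $\e_*>0$ such that, in any bounded domain, a strong solution with $\sup_{t<T}\|u(t)\|_{L^{3,\infty}}\le\e_*$ does not blow up at $T$.
\end{theorem}

For Theorem \ref{thm1} we build into the walls a machine which passes its motion to a smaller copy of itself. The idea of such a fluid machine, and of using a delay followed by an abrupt transition, is due to Tao \cite{Tao}. Ours is a hydraulic circuit. In each stage a column of fluid accelerates through a \emph{fuse}, that is, a valve without moving parts which closes abruptly when the flux reaches a threshold. Stopping the column produces a pressure impulse. A passive linear filter increases this impulse by the factor $1+e^{-2}$ and applies it to the next column, which therefore reaches its own threshold. Filters with gain above one are known in circuit theory \cite{Eps}. The friction needed in the circuit is produced by small obstacles, as in the work of Cioranescu and Murat \cite{CM} and Allaire \cite{All}.

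Section \ref{sec2} contains the preliminaries and the statement of the properties of the fuse. Theorem \ref{thm1} is proved in Section \ref{sec3} and Theorem \ref{thm2} in Section \ref{sec4}. The fuse is constructed in the Appendix.

\section{Preliminaries}\label{sec2}

We write $\|\cdot\|_p$ for the $L^p$ norm, $x=(x',x_3)$, and $f^*(t)=\sup_{s\le t}|f(s)|$. Bogovski\u\i's right inverse of the divergence is used as in \cite[Ch.~III]{Gal}.

\subsection{Stokes systems}\label{S2.1}

A \emph{Stokes system} is a Hilbert space $H$ with a densely defined closed symmetric form $\fa\ge0$, with domain $V$ and operator $\cA$, in which every state $U$ has a velocity field $u$. The field depends linearly on $U$ and lives on a disjoint union of open subsets of $\R^3$. We require $\|u\|_2\le\|U\|_H$, and for $U\in V$ that $u\in H^1_0$ and $\|\nb u\|_2^2\le\fa(U)$. The basic example is $V=V(\Om)$ with $\fa(u)=\|\nb u\|_2^2$. Other examples will have a friction term and some scalar unknowns.

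Put $\|U\|_X=\|\cA^{3/8}U\|_H$. The Sobolev inequality and interpolation give $\|u\|_4\le C\|U\|_X$. For a matrix field $F\in L^2$ let $\Div F$ be the functional $\Phi\mapsto\int F:\nb\varphi$, where $\varphi$ is the velocity of $\Phi\in V$. Let $\cK(t)F=e^{-t\cA}\Div F$. Since $\|\cA^{-1/2}\Div F\|_H\le\|F\|_2$, the spectral theorem gives
\begin{equation}\label{kernel}
\|\cA^{\vartheta}\cK(t)F\|_H\le Ct^{-1/2-\vartheta}\|F\|_2\quad(0\le\vartheta\le1),\qquad
\|\cK(t)F\|_X\le Ct^{-7/8}\|F\|_2 .
\end{equation}
All these constants are absolute. The Navier--Stokes equations take the form
\begin{equation}\label{mild}
U(t)=e^{-t\cA}U_0+\int_0^t\cK(t-s)(u\otimes u)(s)\,ds .
\end{equation}
By contraction in $C([0,T];X)$, this has a unique solution for a time depending only on $\|U_0\|_V$. If $\|u\|_4$ is bounded on $[0,T)$, then \eqref{kernel} shows that $U$ is H\"older continuous in $X$ on $[0,T]$. Then $u\otimes u$ is H\"older continuous in $L^2$, so $U\in C([0,T];V)$ and the solution continues. If the maximal time $T$ is finite, then $\|U(t)\|_V\to\infty$.

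\subsection{Friction from small obstacles}

Let $r>0$. A symmetric matrix field $M$ is an \emph{admissible friction} if it is locally bounded and $|M-mI|\le\alpha_0m$ for a function $m\ge r$. The absolute constant $\alpha_0\in(0,\frac12)$ is fixed in the next proof, which follows the method of \cite{CM,All}.

\begin{lemma}\label{holes}
Let $M$ be a bounded admissible friction on a bounded open set $G$. For small $\delta$ there is a finite union $B_\delta\subset G$ of disjoint closed spheroids with the following properties.

(i) For every smooth divergence-free $\varphi$ on $\R^3$ there are divergence-free $W_\delta\in H^1_0(G)$, bounded in $H^1$ and tending to $0$ in $L^2$, with $W_\delta=\varphi$ on $B_\delta$ and
\[
\int\nb u:\nb W_\delta=-\int_G M\varphi\cdot u+o(1)\|u\|_{H^1}\qquad(\delta\to0),
\]
uniformly for divergence-free $u\in H^1(\R^3)$ vanishing on $B_\delta$. The support of $W_\delta$ is within distance $\delta$ of that of $\varphi$.

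(ii) For such $u$, the $L^2$ norm of $u$ on the $10\delta$-neighborhood of $B_\delta$ is at most $C(r)\|\nb u\|_2$.
\end{lemma}

\begin{proof}
Fix a prolate spheroid. The force needed to translate it with velocity $\xi$ through a Stokes fluid is $\mathsf M\xi$, where $\mathsf M$ is positive definite and not a multiple of $I$ \cite{HB}. Rotations act irreducibly on traceless symmetric matrices. Hence the convex cone generated by the rotations of $\mathsf M$ contains a neighborhood of $I$, and this determines $\alpha_0$.

Consider the cubes of the grid $\delta\mathbb Z^3$ which lie in $G$. By Carath\'eodory's theorem, the mean of $M$ over such a cube is $\sum_{i\le6}\gamma_iO_i\mathsf MO_i^T$, with rotations $O_i$ and $\gamma_i\ge0$. Place in the cube copies of the spheroid, rotated by $O_i$ and scaled by $\gamma_i\delta^3$. Their centers $x_i$ are at distance at least $\delta/8$ from each other and from the faces. Some $\gamma_i$ is at least $r/C$, so (ii) is the capacitary Poincar\'e inequality.

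Let $W_i$ be the exterior Stokes flow equal to $\varphi(x_i)$ on the $i$-th body. It satisfies $|\nb^kW_i|\le C\delta^3|x-x_i|^{-1-k}$. Cut off $W_i$ and its pressure in the annulus $\delta/40<|x-x_i|<\delta/20$, keeping the divergence zero. Outside the body we then have $-\Delta W_i+\nb p_i=-g_i$. Here $g_i$ is bounded, is supported in the annulus, and has integral $\gamma_i\delta^3O_i\mathsf MO_i^T\varphi(x_i)$. Thus $\int\nb u:\nb W_i=-\int u\cdot g_i$. The sum of all $g_i$ converges to $M\varphi$ weakly in $L^2(G)$, hence strongly in $H^{-1}(\R^3)$.

Finally, extend $\varphi-\varphi(x_i)$ from the body to a divergence-free field with bounded gradient, supported in a ball of radius $C\delta^3$. The sum of these fields tends to $0$ in $H^1$. Adding it to $\sum W_i$ gives $W_\delta$.
\end{proof}

\subsection{The fuse}

A \emph{valve} is a Lipschitz domain $\cO$ with an admissible friction $M$ such that, outside a ball, $\cO$ is the double cone $\{|x'|<|x_3|\}$ and $M=rI$. Let $V_\cO$ consist of all divergence-free fields in $H^1_0(\cO)$. Let $q(u)$ be the flux of $u$ from one end to the other, and put
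\[
\fa_\cO(u,\varphi)=\int\nb u:\nb\varphi+Mu\cdot\varphi .
\]
Given $L_*,Q>0$ and a function $f(t)$, we consider the equation
\begin{equation}\label{loaded}
\frac d{dt}\int u\cdot\varphi+\fa_\cO(u,\varphi)-\int u\otimes u:\nb\varphi
=L_*Q\,(f-\dot b-rb)\,q(\varphi),\qquad b=\frac{q(u)}Q,
\end{equation}
for all $\varphi\in V_\cO$. It describes the valve in series with a column of fluid, driven by a pressure difference proportional to $f$. If the valve offered no resistance, $b$ would be equal to
\[
\beta(t)=\int_{-\infty}^te^{-r(t-s)}f(s)\,ds .
\]
We put $z=\beta-b$.

\begin{proposition}\label{fuse}
Let $0<r,\eta,\e,\tau<\frac1{100}$ and $\Lambda\ge1$. There are a valve and constants $L_*,Q,K_0,\varrho_0$ with the following property. Suppose that
\begin{equation}\label{adm}
|f(t)|\le\Lambda(1+T-t)^{-1/16}\qquad(t\le T).
\end{equation}
Let $u$ be a solution of \eqref{loaded} on $(-\infty,T]$ which is continuous in $L^2\cap L^4$ and tends to $0$ in this space as $t\to-\infty$. Then
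\begin{equation}\label{fuseL4}
\|u(t)\|_4\le K_0f^*(t),\qquad \|u(t)\|_{L^4(|x|>\varrho_0)}\le\e f^*(t).
\end{equation}
Moreover there is a time $t_*\in(-\infty,T]\cup\{\infty\}$ such that:

(a) $|z(t)|\le\e f^*(t)$ for $t\le\min(t_*,T)$. If $t_*\le T$, then $\beta^*(t_*)\ge1-\eta$.

(b) Let $t'\le\min(t_*,T)$. Suppose that on $(-\infty,t']$ we have $\beta\ge-\frac1{10}$, and that $\beta$ is nondecreasing from the first time it equals $\frac1{10}$. Then $\beta(t')\le1+\eta$. If in addition $t'=t_*$, then
\[
|b(t)|\le\tfrac32+\int_{t_*}^t|f|\quad(t_*\le t\le T),\qquad
|b(t)|\le\eta+\int_{t_*}^t|f|\quad(t_*+\tau\le t\le T).
\]
\end{proposition}

The proof is in the Appendix.

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We analyze an ideal circuit in \S\ref{S3.1} and approximate it by domains in \S\ref{S3.2}. In \S\ref{S3.3} we show that the cascade persists in one of these domains.

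We fix a small absolute constant $r$, then a large $\la$, and put $\mu=\la^{-1/3}$. We take the fuse of Proposition \ref{fuse} with
\begin{equation}\label{param}
\eta=r/8,\qquad\Lambda=\la^3,\qquad\e=\la^{-6},\qquad\tau=\tfrac12\la^{-3}.
\end{equation}
Put $\gamma=(1+\mu+\mu^2)^{-1}$ and $L=L_*/\gamma$.

\subsection{The circuit}\label{S3.1}

The circuit is a graph with vertices $X_k,Y_k,Z_k$ and a ground $O$. Its edges are grouped in stages. Quantities in stage $k$ are measured in the Navier--Stokes units with length $\la^{-k}$ and time $\la^{-2k}$, and $\pd_k=\la^{-2k}d/dt$. The edges of stage $k$ are the following.
\[
\begin{array}{lll}
\text{edge}&\text{type}&\text{flux}\\ \hline
X_k\to Y_k&\text{inductor, inertance }L&Qa_k\\
Y_k\to O&\text{the fuse, with velocity }u_k&Qb_k\\
Y_k\to Z_k&\text{inductor, inertance }L/\mu&Q\mu c_k\\
Y_k\to X_{k+1}&\text{inductor, inertance }L/\mu^2&Q\mu^2d_k\\
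Z_k\to O&\text{resistor, resistance }\la^2L/\mu&Q\mu m_k\\
X_{k+1}\to Z_k&\text{resistor, resistance }\la^2L/\mu^2&Q\mu^2(e_{k+1}-m_k)
\end{array}
\]
Conservation of mass at the vertices means that
\begin{equation}\label{kirch}
a_k=b_k+\mu c_k+\mu^2d_k,\quad m_k=c_k+\mu d_k-\mu^2a_{k+1},\quad e_{k+1}=m_k+d_k-\mu a_{k+1}.
\end{equation}
A state is thus a sequence $U=(u_k,c_k,d_k)$. With $I_k=LQ^2(a_k^2+\mu c_k^2+\mu^2d_k^2)$, the formulas
\begin{align*}
\|U\|_H^2&=\sum\la^{-k}\big(\|u_k\|_2^2+I_k\big),\\
\fa(U)&=\sum\la^{k}\Big(\fa_\cO(u_k)+rI_k+\la^2LQ^2\big(\mu m_k^2+\mu^2(e_{k+1}-m_k)^2\big)\Big)
\end{align*}
define a Stokes system. Its velocity field lives on the valves, and $\|u\|_4\le\sum\la^{k/4}\|u_k\|_4$.

We allow two index sets. Either $k\in\mathbb Z$, or $k\ge0$ and stage $0$ is a source. In the latter case $Y_0=O$, and the first two edges of stage $0$ are absent. The initial state $U_0$ then has $c_0=d_0=1$ and all other components zero, and solutions are extended by zero to earlier times.

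Define the distribution $p_k$, the normalized pressure at $Y_k$, by the first equation below. The weak form of \eqref{mild} says that
\[
(\pd_k+r)a_k=e_k-p_k,\quad(\pd_k+r)c_k=p_k-\la^2m_k,\quad(\pd_k+r)d_k=p_k-\la^2e_{k+1},
\]
and that $u_k$ satisfies \eqref{loaded} with right side $LQp_k\,q(\varphi)$. Put
\begin{equation}\label{fz}
f_k=e_k+\la^2(\mu m_k+\mu^2e_{k+1}),\qquad \beta_k=(\pd_k+r)^{-1}f_k,\qquad z_k=\beta_k-b_k .
\end{equation}
By \eqref{kirch}, $p_k=\gamma(f_k-(\pd_k+r)b_k)=\gamma(\pd_k+r)z_k$. Therefore $u_k$ solves \eqref{loaded} with input $f_k$. Also
\begin{equation}\label{filter}
\begin{gathered}
(\pd_{k+1}+r\la^{-2})(c_k-\gamma z_k)=-m_k,\qquad(\pd_{k+1}+r\la^{-2})(d_k-\gamma z_k)=-e_{k+1},\\
(\pd_{k+1}+r)(a_{k+1}+\gamma z_{k+1})=e_{k+1}.
\end{gathered}
\end{equation}
For the source we put $z_0=\gamma^{-1}e^{-rt}1_{t\ge0}$ and $t_0=0$. Then \eqref{filter} holds for $k=0$ as well.

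The cascade is described by increasing times $t_k$ with $|z_k(t_k)|=\la^{-2}$, apart from the source. We call $[t_{n-1},t_n]$ the $n$-th \emph{step}. For $t$ in the $n$-th step we consider the conditions
\begin{itemize}
\item[(H1)] $t-t_{n-1}\le2\la^{-2n}$;
\item[(H2)] $|z_k(t)|\le\la^{-2-(k-n)/8}$ for $k\ge n$;
\item[(H3)] $|z_k(t)|\le4$ for $k<n$;
\item[(H4)] $|z_{n-1}(t)-1|\le r$ if $t-t_{n-1}\ge\la^{-2n-1}$.
\end{itemize}

\begin{lemma}\label{circuit}
Let $U$ solve the circuit equations on $(-\infty,T]$. Assume that each $u_k$ is continuous in $L^2\cap L^4$, and that each component tends to $0$ as $t\to-\infty$. Suppose that $T$ belongs to the $n$-th step and that (H1)--(H4) hold up to time $T$. Then every $f_k$ satisfies \eqref{adm} in the units of stage $k$, and at time $T$:
\begin{itemize}
\item[(i)] $T-t_{n-1}\le\frac74\la^{-2n}$;
\item[(ii)] $z_k^*\le\la^{-2-(k-n)}$ for $k>n$, and $f_k^*\le\la^3\min(1,\la^{n-k})$ for all $k$;
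\item[(iii)] $|z_k|\le3$ for $k<n$;
\item[(iv)] $|z_{n-1}-1|\le r/2$ if $T-t_{n-1}\ge\frac12\la^{-2n-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Here $C$ depends only on $r$. In the limit $\la\to\infty$, the linear system \eqref{filter} is triangular with eigenvalues $-1,-1,-r$. So for large $\la$ we have $|c_k|+|d_k|+|a_{k+1}|\le C(z_k^*+z_{k+1}^*)$, and
\begin{equation}\label{fbound}
|e_k|\le C(z_{k-1}^*+z_k^*),\qquad|f_k-e_k|\le C\la^2\mu(z_k^*+z_{k+1}^*).
\end{equation}
If $t$ is in the step $n'$, then $T-t\le3\la^{-2n'}$ by (H1). Also $|f_k(t)|\le C\la^{17/8}\min(1,\la^{-(k-n')/8})$ by (H2), (H3) and \eqref{fbound}. This gives \eqref{adm}, so Proposition \ref{fuse} applies in each stage.

Let $k>n$. Then $\beta_k^*\le C\mu$, so $t_*=\infty$ in stage $k$, and
\[
z_k^*\le C\e\la^2(z_{k-1}^*+z_k^*+z_{k+1}^*).
\]
Hence $\sup_{i\ge k}z_i^*\le\la^{-1}\sup_{i\ge k-1}z_i^*$. Together with \eqref{fbound} this gives (ii).

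Now let $k\le n$, and write $t_n=T$. Use the time $\theta=\la^{2k}(t-t_{k-1})$. For $t\le t_k$ we have $z_k^*,z_{k+1}^*\le\la^{-2}$, so $|f_k-e_k|\le C\mu$. The input $z_{k-1}$ of the filter is at most $\la^{-2}$ in size for $\theta\le0$. It is at most $4$ for $0\le\theta\le\la^{-1}$, and it is within $r$ of $1$ afterwards. For an exact unit step and $\la=\infty$, the first two equations in \eqref{filter} give
\[
c_{k-1}=e^{-\theta},\qquad d_{k-1}=(1-\theta)e^{-\theta},\qquad e_k=(2-\theta)e^{-\theta}.
\]
These two equations are stable with absolute constants. Therefore $|\beta_k|\le C\mu$ for $\theta\le\la^{-1}$, while for $\theta\ge\la^{-1}$ and $t\le t_k$,
\[
f_k=(2-\theta)e^{-\theta}+O(r),\qquad\beta_k=1+(\theta-1)e^{-\theta}+O(r).
\]
The constants in $O(r)$ are absolute once $\la$ is large. Since $\frac12e^{-3/2}>0.11$, we may fix $r$ so that $\beta_k$ is increasing for $\la^{-1}\le\theta\le\frac32$ and would exceed $1.1$ at $\theta=\frac32$.

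Let $t_*$ be the time given by Proposition \ref{fuse} in stage $k$. Since $\e\Lambda<\la^{-2}$, part (a) shows that $t_*\le t_k$ if $k<n$. By part (b), the time $\min(t_*,T)$ corresponds to some $\theta<\frac32$. If $t_*\le T$, then $|\beta_k(t_*)-1|\le\eta$.

Suppose $t_*\le T$, and measure time in the units of stage $k$. On $[t_*,t_*+4\la^{-2}]$ we have $\int|f_k|\le C\mu$ by \eqref{fbound}, and $\beta_k$ changes by at most $C\mu$. On this interval part (b) gives $|z_k|\le3$, and
\[
|z_k-1|\le2\eta+C\mu\le r/2\qquad\text{for }t\ge t_*+\tau .
\]
In particular $t_k\le t_*+\tau$. By (H1), $T-t_k\le3\la^{-2}$, so the interval contains $T$. This proves (i), (iii) and (iv). For the source, (iii) and (iv) are immediate.
\end{proof}

\subsection{The domain}\label{S3.2}

Embed the graph with $k\ge0$ in $\R^3\setminus\{0\}$ and thicken it. We do this so that, near the origin, the picture is invariant under $x\mapsto x/\la$. The ground is spread along a tree which runs to the origin. We obtain disjoint connected open \emph{chambers}, one for each vertex, which are Lipschitz away from the origin. Each edge of stage $k$ is represented by a point in the shell $\la^{-k}<|x|<\la^{1-k}$. Near that point, the two chambers joined by the edge are the two halves of a double cone congruent to $\{|x'|<|x_3|\}$.

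Dilate this picture by a large factor $R$, and put the friction $r\la^{2k}I$ in the $k$-th shell. Then open each double cone as follows, in the units of its stage.
\begin{itemize}
\item For a fuse, insert the valve $\cO$ with its friction.
\item For an inductor of inertance $\mathsf L$, insert a cylindrical throat of radius $\varrho=R^{1/4}$ and length $l=\pi\varrho^2\mathsf L$.
\item For a resistor of resistance $\mathsf R$, insert a throat of radius $\varrho$ and length $l=\varrho$, with the additional friction $\pi\varrho\mathsf R\,I$.
\end{itemize}
A throat is joined to the cones by a tube $\{|x'|<\varsigma(x_3)\}$. Here $\varsigma$ is comparable to $\varrho+(|x_3|-l/2)_+$, $|\varsigma'|+\varsigma|\varsigma''|\le C$, and $\varsigma=|x_3|$ for $|x_3|\ge4l$. Call the resulting open set $G_R$, and let $\fa_R$ be its form with friction.

A divergence-free field $u\in H^1_0(G_R)$ has fluxes $a_k,b_k,\dots$, which satisfy \eqref{kirch}. Conversely, we regard a field on the valves of the circuit as a field on $G_R$. To do so we restrict it to distance $R^{1/2}$ from the center of each valve, in the units of that valve.

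We shall rescale by $\la^{n_j}$, where $n_j$ is constant or tends to infinity. In the second case the stages are renumbered, and the limiting circuit is indexed by $\mathbb Z$.

\begin{lemma}\label{domain}
There are bounded domains $\Om_j\subset G_{R_j}$ with $R_j\to\infty$, smooth away from the origin, and data $u_{0,j}\in\cD(\Om_j)$, supported away from the valves, with the following properties. The Stokes system on $\Om_j$ has \emph{no} friction.

(i) The data are bounded in $H^1$ and tend to $0$ in $L^4$. With $C$ independent of $j$ and $k$,
\begin{equation}\label{flux}
|b_k|+|c_k|+|d_k|\le C\min\big(\la^{k/2}\|u\|_2,\ \la^{-k/4}\|u\|_X\big),\qquad u\in V(\Om_j).
\end{equation}

(ii) After any rescaling as above, let $F\in L^2$ live on the valves. Then $\cK_j(t)F-\cK(t)F\to0$ in $L^4$ and all fluxes converge, locally uniformly in $t>0$. Here $\cK$ belongs to the circuit. If $n_j$ is constant, $e^{-t\cA_j}u_{0,j}$ converges to $e^{-t\cA}U_0$ in the same sense.
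\end{lemma}

\begin{proof}
\emph{Step 1: Test fields.} Fix a smooth field of unit flux in $\cO$, supported away from $\pd\cO$ and homogeneous of degree $-2$ near infinity. Together with $\cD(\cO)$ it spans a dense subspace of $V_\cO$, as one sees by cutting off in the cones. Let $\mathcal S$ be a countable dense set of states with finitely many nonzero stages, whose valve components lie in this subspace. We include $U_0$ in $\mathcal S$.

For $\Phi\in\mathcal S$ we construct $\Phi_R\in H^1_0(G_R)$. In the valves it agrees with $\Phi$. In a throat and its flares, it is the flux of $\Phi$ times
\[
\varsigma^{-2}\psi(x'/\varsigma)\,(x'\varsigma'/\varsigma,\,1).
\]
Here $\psi$ has integral $1$ on the unit disc, is constant for $|x'|\le1-h/\varrho$, and decreases linearly to $0$ at the edge, with $h=\varrho^{-1/2}$. At distance comparable to $R$ from the throats and valves, we join these fields inside the chambers. This is possible by \eqref{kirch}, and it costs $o(1)$ in $H^1$.

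Outside the valves, $\Phi_R$ tends to $0$ in $L^4$, and $\|\nb\Phi_R\|_2^2\le Cl\varrho^{-3}h^{-1}+o(1)\to0$. Its $L^2$ norm also tends to $0$ there, except in the throats of the inductors. Let $u\in H^1_0(G_R)$ be divergence-free, and let $q_u,q_\Phi$ be the fluxes through a throat. Poincar\'e's inequality in the layer of width $h$ gives
\[
\int_{\rm throat}u\cdot\Phi_R=\frac{(1+o(1))\,q_\Phi}{\pi\varrho^2}\Big(lq_u+O\big((l\varrho h^3)^{1/2}\big)\|\nb u\|_2\Big).
\]
For an inductor this is $\mathsf Lq_uq_\Phi+o(1)\|u\|_{H^1}$. For a resistor, after multiplication by the friction, it is $\mathsf Rq_uq_\Phi+o(1)\|u\|_{H^1}$. So $(u,\Phi_R)$ and $\fa_R(u,\Phi_R)$ agree with the corresponding expressions of the circuit, up to $o(1)\|u\|_{H^1}$.

\emph{Step 2: Obstacles.} Take $R_j=j$ for large $j$. Approximate the first $j$ test fields, in all their positions along the chain, by fields in $\cD(G_{R_j})$. Choose a subdomain containing their supports, smooth away from the origin and dilation invariant near it. Perforate each shell by Lemma \ref{holes}, with the same obstacles, up to dilation, in all but finitely many shells. Subtract the correctors $W_\delta$ from the test fields.

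If $\delta$ is small enough depending on $j$, we obtain a domain $\Om_j$ and fields $\Phi_j\in V(\Om_j)$. They are bounded in $H^1$, their fluxes converge to those of $\Phi$, and $\|\Phi_j-\Phi\|_4\to0$. They have the following property. Let $u_j\in V(\Om_j)$ be bounded in $H^1$, and suppose that its fluxes and, weakly, its restrictions to the valves converge to the components of $U$. Then
\begin{equation}\label{mosco}
(u_j,\Phi_j)\to\langle U,\Phi\rangle_H,\qquad(\nb u_j,\nb\Phi_j)\to\fa(U,\Phi).
\end{equation}
Testing with truncations of $U$ shows that $U\in V$. We take for $u_{0,j}$ a smooth approximation of the test field of $U_0$.

The flux through a valve is bounded by $C\|u\|_2$ and by $C\|\nb u\|_2$, in the units of its stage. For an inductor, $\mathsf Lq_u^2\le\int_{\rm throat}|u|^2$, and this integral is at most $C\|\nb u\|_2^2$ by Lemma \ref{holes}(ii). Scaling and interpolation give \eqref{flux}.

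\emph{Step 3: Convergence.} This is the usual argument for Mosco convergence on varying spaces \cite{KS}. Say that $g_j\to g$ strongly if $\limsup\|g_j-\Phi_j\|_2\to0$ as $\Phi\to g$ in $H$, $\Phi\in\mathcal S$. For such $g_j$, the fields $y_j=(1+\cA_j)^{-1}g_j$ are bounded in $H^1$. By \eqref{mosco} they converge weakly to $Y=(1+\cA)^{-1}g$. Moreover $\|y_j\|_{H^1}^2=(g_j,y_j)\to\langle g,Y\rangle_H$. Expanding the square, we get $\|y_j-\Phi_j\|_{H^1}\to\|Y-\Phi\|_V$. Thus $y_j\to Y$ strongly, in $L^4$, and in the sense of fluxes.

The same argument applies when $g_j=\Div F$, with $F$ smooth and compactly supported in the valves. By the Weierstrass theorem, continuous functions of $(1+\cA_j)^{-1}$ preserve strong convergence. Write
\[
e^{-t\cA}=(1+\cA)^{-1}\big[(1+\cA)^2e^{-t\cA}\big](1+\cA)^{-1}.
\]
This gives (ii) for such $F$ and for the data. General $F$ follow by density, \eqref{kernel} and \eqref{flux}.
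\end{proof}

\subsection{Persistence of the cascade}\label{S3.3}

Let $u$ be the strong solution in $\Om_j$ with data $u_{0,j}$. Define $f_k,\beta_k,z_k$ for $k\ge1$ from its fluxes by \eqref{fz}, and keep $z_0$ as above. Let $t_0=0$, and let $t_k$ be the first time at which $|z_k|=\la^{-2}$. Write $n(t)$ for the step containing $t$. Condition (H1) implies
\begin{equation}\label{sum}
\int_0^t(t-s)^{-7/8}\la^{n(s)/2}\,ds\le C\la^{n(t)/4},
\end{equation}
with an absolute constant. Indeed, the step $k$ contributes at most $C\la^{k/4}$.

Let $\e_0$ be a small absolute constant, let $K=4K_0\la^3$, and let $J$ be a large integer. Let $\cZ_n$ be the union of the parts $\{|x|\le\varrho_0\}$ of the valves with $|k-n|\le J$. We add the condition
\begin{itemize}
\item[(H5)] $\|u(t)\|_4\le K\la^{n/4}$ and $\|u(t)\|_{L^4(\Om_j\setminus\cZ_n)}\le\e_0\la^{n/4}$, where $n=n(t)$.
\end{itemize}
Below, $C_K$ denotes constants independent of $J$ and $j$. Under (H1) and (H5), the estimates \eqref{kernel}, \eqref{sum} and \eqref{flux} give
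\begin{equation}\label{apriori}
\|u(t)\|_X\le C_K\la^{n/4},\qquad|b_k|+|c_k|+|d_k|+|z_k|\le C_K\la^{(n-k)/4}.
\end{equation}
For $t\ge t_{n'}$, restart \eqref{mild} at $t_{n'}$ and use $\|(e^{-h\cA}-1)u\|_2\le h^{3/8}\|u\|_X$. This gives $\|u(t)-u(t_{n'})\|_2\le C_K\la^{-n'/2}$. Taking $n'=k+J$, we deduce from \eqref{flux}, \eqref{fz} and \eqref{apriori} that
\begin{equation}\label{old}
|z_k(t)-z_k(t_{k+J})|\le C_K\la^{-J/2}\qquad(t\ge t_{k+J}).
\end{equation}
We fix $J$ so large that the following hold. The bound \eqref{apriori} implies (H2) with a factor $\frac12$ to spare when $k>n+J$. The right side of \eqref{old} is less than $\frac14$. Finally, $K\la^{-J/4}\le\e_0/4$.

\begin{lemma}\label{improve}
Let $j$ be large, and suppose that (H1)--(H5) hold on $[0,t]$. Let $n=n(t)$. Then at time $t$:
\begin{itemize}
\item (H1) is strict, and (H2) is strict for $n<k\le n+J$;
\item $|z_k|<\frac72$ for $n-J\le k<n$;
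\item $|z_{n-1}-1|<r$ if $t-t_{n-1}\ge\frac34\la^{-2n-1}$;
\item (H5) is strict, even with $\cZ_n\cap\cZ_{n+1}$ in place of $\cZ_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose this fails for a sequence $j\to\infty$, at times $s_j$ in steps $n_j$. We may assume that $n_j$ is constant or tends to infinity. Rescale by $\la^{n_j}$, and renumber so that the last step has index $0$. Translate time so that $s_j=0$, and call the solutions $u_j$. Along a subsequence the times $t_k$, $k<0$, converge. If $n_j\to\infty$, the contribution of the initial data tends to $0$ in $X$.

By \eqref{kernel} and (H5), the $u_j$ are locally equi-H\"older in time with values in $X$. Split \eqref{mild} at time $t-1$. The older part is bounded in $\dot H^1$, and the recent part is bounded in $D(\cA_j^{7/16})\subset H^{7/8}(\R^3)$. So we may assume that, locally uniformly in time, all fluxes converge and $u_j\to\bar u$ in $L^4$ on bounded parts of the valves. Put
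\[
d(t)=\limsup_j\|u_j(t)-\bar u(t)\|_4 .
\]
By (H5), $d(t)\le2\e_0\la^{n(t)/4}$. The products $\bar u\otimes(u_j-\bar u)$ tend to $0$ in $L^2$. Hence
\[
\limsup_j\|u_j\otimes u_j-\bar u\otimes\bar u\|_2\le d(t)^2 .
\]
Let $U(t)=\int_{-\infty}^t\cK(t-s)(\bar u\otimes\bar u)\,ds$ in the circuit, with the term coming from $U_0$ added if $n_j$ is constant. The integral converges in $X$, and its part $s<t-1$ also converges in the norm $\fa^{1/2}$. By Lemma \ref{domain}(ii) and \eqref{kernel}, the upper limit of the $L^4$ distance from $u_j(t)$ to the velocity of $U(t)$ is at most
\[
C\int_{-\infty}^t(t-s)^{-7/8}d(s)^2\,ds .
\]
The same bound then holds for the distance from $\bar u(t)$ to that velocity, and therefore for $d(t)$. By \eqref{sum}, the number $\bar d=\sup\la^{-n(t)/4}d(t)$ satisfies $\bar d\le C\bar d^2$. So $d=0$ if $\e_0$ is small.

Thus $\bar u$ is the velocity of $U$, and $u_j-\bar u\to0$ in $L^4$. By \eqref{flux} and Lemma \ref{domain}(ii), the fluxes of $u_j$ converge to those of $U$. By \eqref{apriori}, the functions $z_k$ converge as well.

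The limit $U$ solves the circuit equations and satisfies (H1)--(H4). Because of the friction, the $L^2$ norm of each of its components is controlled by $\|U\|_X$, as in \eqref{flux}. So each component tends to $0$ as $t\to-\infty$, and Lemma \ref{circuit} applies with $T=0$. By its part (ii) and \eqref{fuseL4},
\[
\|\bar u(0)\|_4\le K_0\sum_k\la^{k/4}f_k^*\le2K_0\la^3=K/2 .
\]
In the same way, the norm of $\bar u(0)$ outside $\cZ_0\cap\cZ_1$ is at most $2\e\la^3+K\la^{-J/4}\le\e_0/2$. The other conclusions of Lemma \ref{circuit} also improve on the assertions of the present lemma by a fixed margin. This contradicts the choice of $s_j$.
\end{proof}

\subsection{Conclusion of proof}

Fix a large $j$, and let $\Om=\Om_j$ and $u_0=u_{0,j}$. Conditions (H1)--(H5) hold for small $t$. Let $T$ be the supremum of the times up to which the solution exists and they hold. By (H1), $T<\infty$.

Suppose that only finitely many steps occur before $T$. Then $\|u\|_4$ is bounded, so $u$ continues past $T$. By Lemma \ref{improve}, \eqref{old} and the choice of $J$, all the conditions hold strictly at $T$, except possibly (H2) for $k=n$. If equality holds there, then $T=t_n$. A new step begins, and its conditions hold strictly. In either case (H1)--(H5) persist beyond $T$, a contradiction.

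Hence $t_n\uparrow T$. If $u$ continued to time $T$, then \eqref{flux} would give $z_k\to0$ uniformly as $k\to\infty$. But $|z_k(t_k)|=\la^{-2}$ for all $k$. So $u$ blows up at $T$.

In the $n$-th step $T-t\le3\la^{-2n}$, so (H5) gives $\|u(t)\|_4\le C(T-t)^{-1/8}$. Given $0<\rho<1$, split the integral in \eqref{mild} at $s=T-\rho^2$. By \eqref{kernel} we get $u(t)=u'+u''$ with
\[
\|u'\|_4\le C\rho^{-1/4},\qquad\|u''\|_2\le C\rho^{1/2}.
\]
Chebyshev's inequality yields $|\{|u(t)|>1/\rho\}|\le C\rho^3$. Since $\Om$ is bounded, \eqref{typeI} follows. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec4}

By interpolation and the Sobolev inequality,
\[
\|u\otimes u\|_2\le C\|u\|_{L^{3,\infty}}\|u\|_6\le C\e_*\|\nb u\|_2 .
\]
Maximal regularity in Hilbert spaces \cite{dS}, applied to \eqref{mild}, gives for $t<T$
\[
\|\nb u\|_{L^9(0,t;L^2)}\le T^{1/9}\|\nb u_0\|_2+C\e_*\|\nb u\|_{L^9(0,t;L^2)},
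\]
with an absolute constant. For small $\e_*$ we get $u\otimes u\in L^9(0,T;L^2)$. Since $t^{-7/8}\in L^{9/8}(0,T)$, \eqref{kernel} shows that $\|u\|_4$ is bounded on $[0,T)$. Hence $u$ continues past $T$. \qed

\appendix
\section*{Appendix}
\setcounter{equation}{0}
\setcounter{theorem}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thetheorem}{A.\arabic{theorem}}

We prove Proposition \ref{fuse}. The valve is a long annular duct, divided by thin radial screens with anisotropic friction. The axial flow passes freely between the screens. It also drives a slow rotation, which carries fluid into the screens. Above a threshold this fluid pushes the rotation further, the rotation runs away, and the screens absorb the axial momentum. We first prove this for a one-dimensional model, and then realize the model in a duct.

We may assume $\e\Lambda\le\eta/10$. The auxiliary problems below are solved from rest at a time $t_0$, with bounds independent of $t_0$, and we let $t_0\to-\infty$.

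\subsection*{The model}

A bar denotes the mean over $y\in\R/\mathbb Z$. The unknowns are the axial velocity $w(y,t)$, the speed of rotation $v(t)$, and the pressure gradient $g(t)$:
\begin{equation}\label{model}
\begin{gathered}
w_t+vw_y+(r+\sigma)w=g+sv/A,\qquad\dot v+(r+\ol\sigma)v=A\,\ol{sw},\\
b=\ol w,\qquad\dot b+rb+\ell g=f .
\end{gathered}
\end{equation}
The coefficients are
\[
\sigma=\Sigma\theta+\theta_1,\qquad s=\alpha\Sigma\theta+(r+\ol\sigma)v_*/A,\qquad v_*=1/\log A .
\]
The function $\theta\ge0$ is smooth, has integral $1$, and is supported in $|y|\le v_*\omega$. The function $\theta_1$ is smooth, and $0\le\theta_1\le1/\omega$. It equals $1/\omega$ for $|y|\le(1+v_*)\omega$, and it is supported in the \emph{screen} $|y|\le(1+2v_*)\omega$.

We fix $\alpha=\min(\alpha_0,\eta^{1/2}/4)$. Then we choose, in this order, $\ell$ small, $\Sigma$ large, $A$ large and $\omega$ small. For large $A$ we have $0\le s\le\alpha(r+\sigma)$. In this subsection, constants are independent of $A$ and $\omega$. The symbol $o(1)$ refers to $A\to\infty$, with $\omega$ small depending on $A$, and $o_\omega(1)$ refers to $\omega\to0$ for fixed $A$.

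\begin{lemma}\label{modellem}
Let $f$ satisfy \eqref{adm}, and let $t_*$ be the first time at which $|v|=v_1:=(1+\eta/2)v_*$. Then (a) and (b) of Proposition \ref{fuse} hold for \eqref{model}. Moreover, the constants $\e$, $\frac32$, $\eta$ in the bounds for $|z|$ and $|b|$ can be replaced by $\e/2$, $\frac54$, $\eta/2$.
\end{lemma}

\begin{proof}
The energy $E=b^2+\ell(\ol{w^2}+v^2/A^2)$ satisfies
\begin{equation}\label{energy}
\dot E+rE+\ell\Sigma v^2/A^2\le2fb .
\end{equation}
Hence $\sqrt E\le2f^*/r$, and $\sqrt E$ grows by at most $\int|f|$ over any time interval. Let $b_0=(\pd_t+r)^{-1}g$, so that $z=\ell b_0$. The function $\tilde w=w-b_0$ solves
\[
\tilde w_t+v\tilde w_y+(r+\sigma)\tilde w=-\sigma b_0+sv/A .
\]
So $|\tilde w|\le b_0^*+v^*/A$. Averaging the equation for $w$ gives
\begin{equation}\label{geq}
(1+\ell)g=f+\ol{\sigma w}-\ol sv/A .
\end{equation}
Thus $|w|+|g|+|\dot b|+(|v|+|\dot v|)/A\le Cf^*$. We write the equation for $v$ as
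\[
\dot v+(r+\ol\sigma)(v-v_*b)=\cF,\qquad\cF=A\alpha\Sigma\,\ol{\theta w}.
\]

\emph{Step 1: Proof of (a).} Suppose $v^*\le v_2\le v_1$. Following characteristics backward, for $|y|\le(1+v_*)\omega$ we get
\begin{equation}\label{screen}
|w|\le Cf^*\exp\Big(-\frac{(1+v_*)\omega-|y|}{\omega v_2}\Big)+C\omega f^*+\frac{\alpha v^*}A .
\end{equation}
Inserting this in $\cF$ gives
\begin{equation}\label{vbound}
(1-\alpha^2)v^*\le v_*b^*+CA(e^{-1/v_2}+\omega)f^* .
\end{equation}
Take $v_2=v_1$. For $t\le t_*$ we obtain $v^*/A=o(1)f^*$, and then $\ol{\sigma|w|}=o(1)f^*$ by \eqref{screen}. So \eqref{geq} gives $g=f/(1+\ell)+o(1)f^*$. Consequently $|z|\le2\ell f^*/r\le\e f^*/2$. Since $\tilde w_t+v\tilde w_y+r\tilde w=-\sigma w+sv/A$, we also have
\begin{equation}\label{uniform}
\|w-b_0\|_{L^1}=o(1)\qquad(t\le t_*).
\end{equation}
Now take $v_2=(1-\eta/2)v_*$, so that $Ae^{-1/v_2}\le A^{-\eta/2}=o(v_*)$. As long as $\beta^*\le1-\eta$, \eqref{vbound} shows that $|v|$ cannot reach $v_2$. This proves (a).

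\emph{Step 2: The force of the screen.} Since $|\dot v|\le CA$, the speed $v$ is constant up to $o_\omega(1)$ on time intervals of length $\sqrt\omega$. Applying the argument for \eqref{screen} on such an interval, we get
\begin{equation}\label{Fup}
|\cF|\le CAe^{-1/|v|}+\alpha^2\Sigma|v|+o_\omega(1).
\end{equation}
Suppose that $v\ge v_*/2$ and that the fluid enters the screen with $w\ge\frac14$. Integration along characteristics gives $w\ge\frac14\exp(-\int^y\sigma/v)-o_\omega(1)$ in the screen, where the integral starts at its left edge. The integral of $\theta_1$ up to the right end of the support of $\theta$ is at most $1+3v_*$. Therefore
\begin{equation}\label{Flow}
\begin{aligned}
\cF&\ge\tfrac14A\alpha\,e^{-(1+3v_*)/v}\,v(1-e^{-\Sigma/v})-o_\omega(1)\\
&\ge C^{-1}Ae^{-1/v}\min(v,1)-o_\omega(1).
\end{aligned}
\end{equation}

\emph{Step 3: The threshold.} Assume the hypothesis of (b). We claim that
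\begin{equation}\label{track}
v>v_*(b-\eta/4)\qquad\text{for }t\le t'.
\end{equation}
This is true near $-\infty$. Let $t_1$ be the first time at which $\beta=\frac1{10}$. Then $\tilde w(\cdot,t_1)\ge-0.11$, and $T-t_1\le C$ by \eqref{adm}. After $t_1$, and as long as \eqref{track} holds, we have $0<v\le v_1$. So the fluid moves to the right by a distance $o(1)$. Fluid which enters the screen has then not met it since $t_1$, and it still has $\tilde w\ge-0.11$.

Consider a first time of equality in \eqref{track}. If $|v|\le v_*/2$, then $\cF\ge-\alpha^2\Sigma v_*-o(v_*)$ by \eqref{Fup}. Otherwise $b\ge\frac12$, so the entering fluid has $w\ge\frac14$, and \eqref{Flow} gives the same bound. Also $|\dot b|\le5\Lambda$ for $t\le t_*$. Hence
\[
\frac d{dt}(v-v_*b)\ge v_*\Big(\frac{\Sigma\eta}4-\frac{\Sigma\eta}{16}-5\Lambda-o(1)\Big)>0
\]
if $\Sigma$ is large. This proves \eqref{track}. As $v\le v_1$, we obtain $b\le1+3\eta/4$, and so $\beta(t')\le1+\eta$.

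\emph{Step 4: The runaway.} Let $t'=t_*$. Then $v(t_*)=v_1$, $|\beta(t_*)-1|\le\eta$ and $\sqrt{E(t_*)}\le\frac54$. The first bound for $|b|$ follows from \eqref{energy}. For the second we may assume $T\ge t_*+\tau$.

At time $t_*$ we have $w\ge\frac12$ on the half period to the left of the screen. So \eqref{Flow} applies until the fluid has moved by $\frac12$, provided this takes time $o(1)$. For $v\ge v_1$ we have $Ae^{-1/v}\ge A^{\eta/3}$. Thus $\dot v\ge A^{\eta/4}v$ for $v_1\le v\le1$, and $\dot v\ge A/C$ for $1\le v\le A^{3/4}$. The displacement therefore equals $\frac12$ at a time $t_2=t_*+o(1)$, and
\[
A/C\le v(t_2)^2\le CA,\qquad\|(w-b)(t_2)\|_{L^2}=o(1).
\]
The last bound follows from \eqref{uniform}, since $w$ and $\frac d{dt}\|w-b\|_{L^1}$ are bounded above.

Let $\kappa$ be $s$ or $\sigma$, and let $\Theta_\kappa$ be the primitive of $\kappa-\ol\kappa$ with mean zero. It is bounded by $C$, and \eqref{model} gives
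\begin{equation}\label{corr}
\frac d{dt}\ol{\Theta_\kappa w}=v\,\ol{\kappa(w-b)}+O(1).
\end{equation}
Hence $\cH=v^2/2-A\,\ol{\Theta_sw}$ satisfies
\begin{equation}\label{Heq}
\dot\cH=v\big(A\ol sb-(r+\ol\sigma)v\big)+O(A).
\end{equation}
Consider the maximal interval $[t_2,t_3]\subset[t_2,t_*+\tau]$ on which
\[
b\ge\eta/4,\qquad\cH\ge\cH(t_2)/2,\qquad\|w-b\|_{L^2}\le\delta_1 .
\]
If the constant $\delta_1$ is small, then $\cH\le v^2\le3\cH$ on this interval. We have $\ol s\ge\alpha\Sigma$ and $r+\ol\sigma\le2\Sigma$. So \eqref{Heq} gives $\dot\cH\ge\alpha\eta\Sigma Av/10$ whenever $\sqrt\cH\le\alpha\eta A/32$. It follows that
\begin{equation}\label{vlow}
v\ge\sqrt\cH\ge\min\Big(\sqrt{\cH(t_2)}+\frac{\alpha\eta\Sigma A}{20}(t-t_2),\ \frac{\alpha\eta A}{32}\Big).
\end{equation}
In particular $\sup v^{-1}+\int(v^{-1}+|\dot v|v^{-2})\,dt\le CA^{-1/2}$ on $[t_2,t_3]$. On the other hand,
\[
\frac12\frac d{dt}\|w-b\|_{L^2}^2\le-b\,\ol{\sigma(w-b)}+\frac vA\,\ol{s(w-b)} .
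\]
Insert \eqref{corr} and integrate by parts in time. This gives $\|w-b\|_{L^2}=o(1)$ on $[t_2,t_3]$. So either $t_3=t_*+\tau$ or $b(t_3)=\eta/4$.

In the first case, \eqref{vlow} gives $v/A\ge\alpha\eta/32$ for a time at least $\tau/2$, if $\Sigma$ is large. Then \eqref{energy} gives $\ell\Sigma\alpha^2\eta^2\tau\le C(r,\Lambda)$, which is false for large $\Sigma$. Hence $b(t_3)=\eta/4$.

By \eqref{Heq}, $\cH$ decreases when $v>4A\Lambda/r$. So $v/A\le8\Lambda/r$ on $[t_2,t_3]$. For small $\ell$ we conclude that $\sqrt{E(t_3)}\le\eta/2$. The second bound for $|b|$ now follows from \eqref{energy}.
\end{proof}

\subsection*{The cross-section}

The parameters of the model are now fixed. We use the following consequence of \eqref{adm}. Suppose $\mathcal E\ge0$ vanishes at $-\infty$ and $\dot{\mathcal E}+\frac r2\mathcal E\le Cf^*\mathcal E+\delta f^{*2}$. Then
\begin{equation}\label{gron}
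\mathcal E\le C'\delta f^{*2},
\end{equation}
with $C'$ independent of $\delta$ and $f$. Indeed, $Cf^*\le r/4$ except on a time interval of bounded length.

First add $-\nu w_{yy}$ to the first equation in \eqref{model}. The inviscid solution satisfies $|w_y|\le Cf^*$. So the energy $E$ of the difference of the two solutions obeys \eqref{gron} with $\delta=C\nu$. We fix $\nu$ small and put $d=\nu^{-1/2}$. The viscous solution is bounded by $Cf^*$, together with two derivatives in $y$.

Let $n$ be a large integer, $\rho_n=nd/2\pi$ and $h=\rho_n^{1/2}$. Let $S=\{\rho_n<|x'|<\rho_n+h\}$, with polar angle $\phi$. On $S\times\R$ define the admissible friction
\[
M=(r+\sigma)I-s\,(e_\phi\otimes e_3+e_3\otimes e_\phi),
\]
where $\sigma$ and $s$ are evaluated at $y=n\phi/2\pi$. Put $Q=dA|S|$. We consider fields $u=(u',u_3)$ which do not depend on $x_3$, vanish on $\pd S$, and satisfy
\begin{equation}\label{plane}
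\begin{gathered}
\pd_tu+u'\cdot\nb u-\Delta u+Mu+\nb p=dAg\,e_3,\qquad\dv u'=0,\\
\int_Su_3=Qb,\qquad\dot b+rb+\ell g=f .
\end{gathered}
\end{equation}
This is the two-dimensional Navier--Stokes system, coupled to a scalar through bounded linear terms. It is globally well posed.

Compare its solution with $\chi(|x'|)\,d\,(ve_\phi+Awe_3)$, where $(v,w)$ solves the viscous model. Here $\chi$ vanishes on $\pd S$, has mean $1$, and is constant at distance greater than $1$ from $\pd S$. This field is divergence-free and is bounded by $Cf^*$, uniformly in $n$. The oscillating part of its azimuthal friction is balanced by a pressure depending on $y$. The remaining error in \eqref{plane} is $O(f^*)$ within distance $1$ of $\pd S$, and $O(f^*/h)$ elsewhere. The energy estimate for the difference, divided by $|S|$, therefore gives \eqref{gron} with $\delta=C/h$.

We fix $n$ so large that the flux $b$ of \eqref{plane} differs from that of \eqref{model} by at most $\e f^*/4$.

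\subsection*{The duct}

It remains to end the duct $S\times\R$ without disturbing the flow. We choose three large numbers $D_0$, $N_1$, $N$, in this order, and put $L_*=N/(\ell|S|)$.

For $\zeta\in[0,2]$ we define cross-sections $D(\zeta)S$ and frictions $M_\zeta$, smooth in $\zeta$. On $[0,1]$ we have $D=1$, and $M_\zeta$ passes from $M$ to $rI$ through convex combinations. On $[1,2]$ we have $M_\zeta=rI$, and $D$ increases from $1$ to $D_0$. Let $u^\zeta$ solve the first line of \eqref{plane} with these coefficients. Its axial pressure gradient $G^\zeta(t)$ is determined by prescribing the flux $Qb(t)$, where $b$ comes from \eqref{plane}. Thus $u^0$ is the solution of \eqref{plane}.

We use the standard global $W^{2,1}_p$ theory for two-dimensional flows, together with the damping for large negative times. It gives $|\dot b|\le Cf^*$. It also bounds $u^\zeta$ and its $\zeta$-derivatives by $C(D_0)f^*$ in $W^{2,1}_p$ on unit time intervals, for every $p<\infty$.

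We need one bound which is uniform in $D_0$. For $\zeta\ge1$ the flow is axial and solves $(\pd_t-\Delta+r)u_3=G$. By comparison with the solution of $(r-\Delta)\psi=1$, $\psi|_{\pd(DS)}=0$, we have $|u_3|+|\pd_nu_3|\le CG^*$, where $\pd_nu_3$ is the normal derivative on the boundary. Integrating the equation over $DS$ gives $D^2G^*\le Cf^*+CDG^*$. Hence
\begin{equation}\label{wide}
|G|+|u_3|\le Cf^*/D^2
\end{equation}
for large $D$. In particular $|u^\zeta|\le Cf^*$, with $C$ independent of $D_0$.

The valve $\cO$ consists of the following pieces. In the middle is $S\times(-N/2,N/2)$, where $\zeta=0$. On each side there follows a \emph{taper} of length $N_1$, in which $\zeta=\zeta(x_3)$ goes from $0$ to $2$. It is constant near the ends of the taper, and its $k$-th derivative is $O(N_1^{-k})$. Then comes a \emph{mouth}, with cross-section $D_0S$ and length $2D_0$. The mouth opens into the truncated cone $\{|x'|<|x_3|\}$. In the mouths and the cones the friction is $rI$.

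We define an approximate solution $\bar u$. Let $\mathcal B$ be Bogovski\u\i's operator on $S$, and put $\hat u(x')=D^2u_3^\zeta(Dx')$. In the middle and in the tapers we set
\[
\bar u_3=u_3^\zeta,\qquad
\bar u'=(u^\zeta)'+\frac{\pd_3D}D\,x'u_3^\zeta-\frac{\pd_3\zeta}D\,(\mathcal B\,\pd_\zeta\hat u)(x'/D).
\]
This field is divergence-free and vanishes on the wall.

In the first half of a mouth we pass from $u^2$ to $Qb(t)D_0^{-2}B(x/D_0)$, after translating the origin to the mouth. Here $B$ is a fixed smooth divergence-free field of unit flux. It is axial in the mouth, spreads inside a narrow cone afterwards, and decays like $|x|^{-2}$. The passage uses a cut-off in $x_3$ on the scale $D_0$ and a Bogovski\u\i\ correction in the cross-section.

For large $N_1$ we have $|\bar u|\le C_1f^*$, with $C_1$ independent of $D_0,N_1,N$. The flux of $\bar u$ is $Qb$.

Equation \eqref{loaded} belongs to the Stokes system with
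\[
\|u\|_H^2=\|u\|_2^2+L_*q(u)^2,\qquad\fa(u)=\fa_\cO(u)+rL_*q(u)^2 .
\]
For this system $\cA\ge r/2$. We estimate the residual of $\bar u$ in $L^9(t-1,t;V')$.
\begin{itemize}
\item In the middle, the pressure gradient contributes $NdAg\,q(\varphi)=L_*Q\ell g\,q(\varphi)$. This is exactly the right side of \eqref{loaded}.
\item In the tapers, the gradients $G^\zeta$ contribute $q(\varphi)\int G^\zeta dx_3$. Since $|q(\varphi)|\le L_*^{-1/2}\|\varphi\|_H$, this has norm at most $C(D_0)N_1N^{-1/2}f^*$.
\item Every other term in the tapers contains a derivative of $\zeta$. This includes the transverse pressure after an integration by parts, as it vanishes for $\zeta\ge1$. These terms have norm at most $C(D_0)N_1^{-1/2}f^*$.
\item In the mouths and the cones, $\bar u$, $\nb\bar u$ and $\pd_t\bar u$ are at most $CD_0^{-1/2}f^*$ in $L^9_tL^2_x$. This follows from \eqref{wide} and maximal regularity \cite{dS}. The residual there obeys the same bound.
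\end{itemize}
So the residual is at most $\delta f^*(t)$, where $\delta$ is as small as we wish.

Let $u$ be as in Proposition \ref{fuse}, and put $\xi(t)=\|u-\bar u\|_H+\|u-\bar u\|_4$. By \eqref{kernel} and $\cA\ge r/2$,
\[
\xi(t)\le C\delta f^*(t)+C\int_{-\infty}^t\big(1+(t-s)^{-7/8}\big)e^{-r(t-s)/4}\big(C_1f^*\xi+\xi^2\big)(s)\,ds,
\]
where $C$ depends only on $r$. We have $\xi\to0$ as $t\to-\infty$. By \eqref{adm}, the factor $C_1f^*$ is small except on an interval whose length does not depend on $D_0,N_1,N$. Gronwall's inequality and a continuity argument give $\xi\le C'\delta f^*$, with $C'$ independent of these parameters.

For small $\delta$, the normalized flux of $u$ therefore differs from that of \eqref{model} by at most $\e f^*/2$. Since $\e\Lambda\le\eta/10$, Lemma \ref{modellem} gives (a) and (b). Finally, $\|\bar u\|_4\le Cf^*$ with $C$ depending on the valve, and $|\bar u|\le Cf^*|x|^{-2}$ at infinity. This gives \eqref{fuseL4} for large $K_0$ and $\varrho_0$. \qed

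\end{document}
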